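\documentclass[11pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conjecture}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newtheorem{example}[remark]{Example}
\numberwithin{equation}{section}

\newcommand{\on}{\operatorname}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bF}{\mathbb F}
\newcommand{\bK}{\mathbb K}
\newcommand{\Zb}{\overline{\mathbb Z}}
\newcommand{\fg}{\mathfrak g}
\newcommand{\ff}{\mathfrak f}
\newcommand{\fw}{\mathfrak w}
\newcommand{\mA}{\mathcal A}
\newcommand{\mO}{\mathcal O}
\newcommand{\mP}{\mathcal P}
\newcommand{\sG}{\mathsf G}
\newcommand{\sT}{\mathsf T}
\newcommand{\st}{\mathrm{st}}
\newcommand{\EP}{\mathrm{EP}}
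\newcommand{\reg}{\mathrm{reg}}
\newcommand{\aff}{\mathrm{aff}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Hom}{\on{Hom}}
\newcommand{\End}{\on{End}}
\newcommand{\vol}{\on{vol}}
\newcommand{\Br}{\on{Br}}
\newcommand{\ind}{\on{ind}}
\newcommand{\hH}{\widehat H}

\begin{document}
\title{The generic packet conjecture for Fargues--Scholze $L$-packets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every Fargues--Scholze $L$-packet of a quasi-split $p$-adic
group contains a generic representation, for every Whittaker datum and with
no restriction on $p$. In particular, the Fargues--Scholze part of the
Bernstein center acts faithfully on the Gelfand--Graev representation. We also
deduce Shahidi's tempered packet conjecture from the stability of $L$-packets
and their compatibility with cuspidal support. The proof rests on a
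congruence, modulo prime divisors of $q-1$, which ties formal degrees to
Whittaker models.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
\subsection{}\label{opening}
Let $F$ be a finite extension of $\mathbb Q_p$ with residue field $\bF_q$.
A cuspidal representation of $\SL_2(\bF_q)$ of dimension $q-1$ can be inflated
to either of the two standard maximal compact subgroups of $\SL_2(F)$ and then
compactly induced. The resulting representations $\pi_1,\pi_2$ form an
$L$-packet, and for each Whittaker datum exactly one of them is generic. If
the pro-$p$ Iwahori subgroup has volume one, their formal degrees satisfy
\[
d(\pi_1)+d(\pi_2)=\frac{2}{q+1}.
\]
At $q=1$ the right side equals the number of generic members of the packet.

We show that this coincidence comes from a congruence between two test
functions, which holds on every simply connected quasi-split group. The
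congruence forces a stable packet to contain a generic representation. The
argument needs no construction of the members of the packet, and so it applies
to all groups in all residue characteristics.

\subsection{The stable projection}
Let $G$ be a quasi-split connected reductive group over $F$. Call
$\gamma\in G(F)$ \emph{elliptic} if it is strongly regular and its centralizer
is anisotropic modulo the center of $G$. We write $\Theta_\pi$ for the
character of a representation $\pi$.

\begin{definition}
Let $\Theta$ be a class function on the elliptic set. Its \emph{stable
projection} $\Theta^\st$ is the function whose value at $\gamma$ is the
average of $\Theta$ over the finitely many $G(F)$-conjugacy classes in the
stable class of $\gamma$.
\end{definition}

\begin{example}
In Section \ref{opening} we have
$\Theta_{\pi_1}^\st=\frac12(\Theta_{\pi_1}+\Theta_{\pi_2})$. For any discrete
series representation $\pi$, one expects $\Theta_\pi^\st$ to be a positive
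multiple of the stable character of the $L$-packet of $\pi$.
\end{example}

\subsection{Statement of the generic packet conjecture}
Fix a Whittaker datum $\fw=(B,\psi)$, where $B$ is a Borel subgroup with
unipotent radical $U$ and $\psi$ is a generic character of $U(F)$. An
irreducible representation $\pi$ is \emph{$\fw$-generic} if
$\Hom_{U(F)}(\pi,\psi)\neq0$. Shahidi \cite[\S9]{Sh} conjectured that every
tempered $L$-packet has a generic member.

Fargues and Scholze \cite{FS} attach a semisimple $L$-parameter $\varphi_\pi$
to every irreducible representation $\pi$ of $G(F)$. The nonempty fibers of
$\pi\mapsto\varphi_\pi$ are the \emph{Fargues--Scholze $L$-packets}. For these
packets the conjecture takes the following form, which is also predicted by
the categorical local Langlands conjecture.

\begin{conjecture}\label{conj}
Every Fargues--Scholze $L$-packet of $G(F)$ contains a $\fw$-generic
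representation.
\end{conjecture}

\subsection{Main results}
Our first result is a statement of harmonic analysis.

\begin{thm}\label{main 1}
Let $\pi$ be a supercuspidal representation of $G(F)$. Suppose that
\[
\Theta_\pi^\st=\sum_i a_i\Theta_{\pi_i}
\]
on the elliptic set, where the $\pi_i$ are finitely many distinct
supercuspidal representations. Then some $\pi_i$ with $a_i\ne0$ is
$\fw$-generic.
\end{thm}

\begin{thm}\label{main 2}
Conjecture \ref{conj} holds for every $p$-adic field $F$, every quasi-split
$G$ and every $\fw$.
\end{thm}

If $\varphi$ is bounded, all members of its packet are tempered, since their
cuspidal supports are unitary. Thus Theorem \ref{main 2} contains Shahidi's
conjecture for Fargues--Scholze packets with bounded parameter. For general
tempered packets we use the following expected form of stability (compare
\cite[\S9]{Sh} and \cite{V2}).
\begin{itemize}
\item[(S)] For every Levi subgroup $M$ of $G$, including $G$, the discrete
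series of $M(F)$ is partitioned into finite sets, called packets. If $\pi$
lies in the packet $\Pi$, then $\Theta_\pi^\st=\sum_{\tau\in\Pi}c_\tau\Theta_\tau$
on the elliptic set of $M(F)$, with all $c_\tau>0$.
\end{itemize}
A \emph{tempered packet} is then the set of constituents of the
representations induced from one packet of some $M$.

\begin{thm}\label{main 3}
Assume \textup{(S)}. Every packet of discrete series of $G(F)$ has a member
with the same cuspidal support as a $\fw$-generic discrete series
representation. If moreover, for each $M$, discrete series representations
with the same cuspidal support lie in the same packet, then every tempered
packet of $G(F)$ contains a $\fw$-generic member.
\end{thm}

\begin{remark}
Theorems \ref{main 1} and \ref{main 2} are unconditional. We do not prove (S).
Nor do we prove that the generic member is unique, or that it can be chosen
tempered whenever a Fargues--Scholze packet with unbounded parameter contains
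a tempered representation.
\end{remark}

The proof of Theorem \ref{main 1} has two steps. Suppose first that $q-1$ has
a large prime divisor $\ell$. We show that the Euler--Poincar\'e function is
stably congruent modulo $q-1$ to a function which sees only the regular
unipotent orbits. If no $\pi_i$ were generic, $d(\pi)$ would be divisible by
$\ell$, and Schur orthogonality forbids this. In general we lift the $\pi_i$
to an unramified extension of large prime degree, where such an $\ell$ exists,
and descend the Whittaker model.

\subsection{Whittaker categories}
In connection with the $\rho$-Bessel sheaves of Braverman and Kazhdan
\cite{BK}, Chen \cite{C1,C2} introduced central complexes on a maximal torus
and related them to the Whittaker category. Bezrukavnikov and Deshpande
\cite{BD} proved the corresponding equivalence for $\ell$-adic sheaves. Over a
finite field, therefore, a central object is determined by its Whittaker
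average. The program of \cite{BK} concerns local fields. There the
$\rho$-Bessel distributions are rational elements of the Bernstein center whose
value on $\pi$ depends only on $\varphi_\pi$. We obtain the analogous
statement in this setting.

\begin{corollary}\label{Whit}
\begin{enumerate}
\item Let $z$ be an element of the Bernstein center of $G(F)$ which is
constant on each Fargues--Scholze packet, for instance an excursion operator.
If $z$ annihilates the Gelfand--Graev representation
$\ind_{U(F)}^{G(F)}\psi$, then $z=0$.
\item Suppose that $\varphi_\pi$ does not factor through a proper Levi
subgroup. Then there is a Hecke operator $T_V$ on $\on{Bun}_G$ such that
$(i_1^*T_Vi_{1*}\pi)_{U(F),\psi}\neq0$. Here $i_1$ is the inclusion of the
stratum of the trivial bundle.
\end{enumerate}
\end{corollary}

Part (2) is an analogue, at such parameters, of the theorem of F\ae rgeman and
Raskin \cite{FR}. See \cite{HM} for the role of this non-vanishing in the
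categorical local Langlands conjecture.

\subsection{Related work}
Generic members were known to exist for classical groups, by twisted endoscopy
\cite{Kon,A2}, for $G_2$ \cite{GS}, and for explicitly constructed packets,
such as regular supercuspidal packets when $p$ is large \cite{DR,FKS}. For tame
supercuspidal representations, Cotner and Feng \cite{CF} study the explicit
parameters by means of Tate cohomology. We know of no earlier result that
covers all groups, or even all packets of $E_8$ when $p=2$.

Several ideas used below are borrowed. Computing $\Theta^\st$ by averaging the
formula of \cite{HKW} is due to Fu \cite{Fu}, following a suggestion of
Scholze, and was developed by Hansen \cite{Ha}. Lemma \ref{stable Green} is
known for large $p$ \cite{W3,KV,DR}. Our proof of it uses very regular elements
in the manner of Henniart and of Chan and Oi \cite{CO}. Section \ref{base
change} builds on Treumann and Venkatesh \cite{TV}. Base change of large prime
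degree appears in \cite{BFHKT,CF}, and Tate cohomology of Whittaker models in
\cite{DN}.

\subsection{Organization}
Section \ref{notations} fixes notation. Section \ref{Hecke} proves that the
stable projection has bounded denominators. Section \ref{Green} constructs the
test functions, and Section \ref{integrality} shows that supercuspidal
characters are integral on them. Section \ref{base change} treats unramified
base change. Theorem \ref{main 1} is proved in Section \ref{proof 1}, and the
remaining results in Section \ref{proof 2}.

\section{Notations}\label{notations}
Representations are smooth, and complex unless stated otherwise. Supercuspidal
representations are irreducible. We write $\ind$ for compact induction, and
$i_P$, $r_P$ for normalized parabolic induction and restriction. Let
$\Gamma_F$ be the absolute Galois group, $T_0\subset B$ a maximal torus, and
$W$ the absolute Weyl group. A constant is \emph{universal} if it depends only
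on the absolute root system of $G$; in particular it does not depend on $F$.
An example is the order $\kappa$ of the automorphism group of this root system.

For each prime $\ell\neq p$ we fix an isomorphism
$\mathbb C\simeq\overline{\mathbb Q}_\ell$. Thus $\Zb_\ell\subset\mathbb C$, and
a congruence modulo $\ell$ means one modulo the maximal ideal of $\Zb_\ell$.
One such isomorphism is used to define $\varphi_\pi$. The Haar measure on
$G(F)$ gives open pro-$p$ subgroups a volume in $p^\bZ$, and $e_K$ is the
averaging idempotent of a compact subgroup $K$.

Now let $G$ be semisimple and simply connected, with Lie algebra $\fg$ and Weyl
discriminant $D$. The elliptic pairing is
\begin{equation}\label{pairing}
\langle\Theta_1,\Theta_2\rangle=\sum_T\frac1{|W_T|}\int_{T(F)}
|D(t)|\,\Theta_1(t)\overline{\Theta_2(t)}\,dt .
\end{equation}
Here $T$ runs over the $G(F)$-classes of elliptic maximal tori,
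$W_T=N_G(T)(F)/T(F)$, and $\vol T(F)=1$. The map $\Theta\mapsto\Theta^\st$ is an
orthogonal projection. For elliptic $\gamma$ put
$O_\gamma(f)=\int_{G(F)}f(g^{-1}\gamma g)dg$. For a nilpotent orbit
$\mO\subset\fg(F)$ let $\mu_\mO$ be its orbital integral, with $\mu_0$ the
evaluation at $0$. For $f\in C_c^\infty(G(F))$ we write $\mu_\mO(f)$ for
$\mu_\mO(f\circ\exp)$. Homogeneity always refers to scaling by squares in
$F^\times$. We use the following results of Harish-Chandra \cite{HC1,HC2}.
\begin{itemize}
\item[(H1)] Let $\pi$ be supercuspidal and $m$ a matrix coefficient. Then
$d(\pi)O_\gamma(m)=m(1)\Theta_\pi(\gamma)$ for elliptic $\gamma$, and the other
regular semisimple orbital integrals of $m$ vanish. For irreducible $\tau$,
the number $\langle\Theta_\tau,\Theta_\pi\rangle$ is $1$ if $\tau\simeq\pi$ and
$0$ otherwise.
\item[(H2)] The function $|D|^{1/2}\Theta_\tau$ is locally bounded. Near $0$ we
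have $\Theta_\tau(\exp X)=\sum_\mO c_\mO(\Theta_\tau)\widehat\mu_\mO(X)$, where
$\widehat\mu_\mO$ is homogeneous of degree $-\frac12\dim\mO$. For semisimple
$s$, the function $\Theta_\tau(s\exp X)$ has such an expansion on the
centralizer $\fg_s(F)$.
\item[(H3)] The orbital integral of $f$ at $\exp X$, for small regular $X$, is
$\sum_\mO\Gamma_\mO(X)\mu_\mO(f)$. The Shalika germs $\Gamma_\mO$ are linearly
independent, and $\Gamma_\mO$ is homogeneous of degree $-\frac12\dim\mO$.
\end{itemize}

\section{Hecke operators and the stable projection}\label{Hecke}
Let $G$ be quasi-split reductive, and let $\gamma$ be elliptic with centralizer
$T$. The conjugacy classes in the stable class of $\gamma$ are parametrized by
$\mathfrak D(T)=\ker(H^1(F,T)\to H^1(F,G))$. By the theorems of Kneser and
Tate--Nakayama, this is the image of
$H^1(F,T_{\rm sc})=X_*(T_{\rm sc})_{\Gamma_F}$ in $X_*(T)_{\Gamma_F}$. Since
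$T_{\rm sc}$ is anisotropic, $\mathfrak D(T)$ is a quotient of
$Q^\vee/\kappa Q^\vee$, where $Q^\vee=X_*(T_{\rm sc})$ is the coroot lattice.
Let $\gamma_\lambda$ be the class attached to $\lambda\in Q^\vee$.

\begin{prop}\label{denominator}
There is a universal integer $N\geq1$ with the following property. For every
irreducible $\pi$, the function $N\Theta_\pi^\st$ is the restriction to the
elliptic set of a finite $\bZ$-linear combination of characters of irreducible
representations with parameter $\varphi_\pi$.
\end{prop}
\begin{proof}
Let $V$ be an irreducible representation of $\widehat G$ with highest weight
$\mu\in Q^\vee$. By \cite[Proposition 6.4.5 and Theorem 6.5.2]{HKW}, applied
with $b=1$, the complex $i_1^*T_Vi_{1*}\pi$ has cohomology of finite total
length, and the character of its Euler characteristic at an elliptic $\gamma$ is
\begin{equation}\label{HKW formula}
\sum_{\lambda\in Q^\vee}\dim V[\lambda]\;\Theta_\pi(\gamma_\lambda).
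\end{equation}
The sign $(-1)^{\langle2\rho,\mu\rangle}$ of \emph{loc.\ cit.} is $1$ here, and
conventions that exchange $V$ with its dual do not affect what follows. Hecke
operators commute with excursion operators \cite[\S IX.5]{FS}, so all
constituents of this complex have parameter $\varphi_\pi$.

Let $\Lambda$ be a set of representatives for $Q^\vee/\kappa Q^\vee$. The
element $\sum_{w\in W}\sum_{\lambda\in\Lambda}e^{w\lambda}$ is $W$-invariant,
so it is a $\bZ$-linear combination of characters of such $V$. Its weights are
equidistributed in $\mathfrak D(T)$ for every elliptic $T$. The corresponding
combination of the sums \eqref{HKW formula} is therefore
$|W||\Lambda|\,\Theta^\st_\pi(\gamma)$.
\end{proof}

If $G$ is semisimple and simply connected and $\pi_1,\pi_2$ are supercuspidal,
then (H1) gives
\begin{equation}\label{bounded}
\langle\Theta_{\pi_1}^\st,\Theta_{\pi_2}\rangle\in N^{-1}\bZ\cap[-1,1].
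\end{equation}

\begin{lemma}\label{reduction}
It suffices to prove Theorem \ref{main 1} for semisimple simply connected
groups.
\end{lemma}
\begin{proof}
Let $\iota:G_{\rm sc}\to G$ be the natural map. Pullback along $\iota$ commutes
with the stable projection, because $H^1(F,T_{\rm sc})\to\mathfrak D(T)$ is a
surjective homomorphism. The representation $\pi\circ\iota$ is a sum of $m\geq1$
supercuspidal representations, all conjugate under $G_{\rm ad}(F)$ to one of
them, say $\pi_0$. They have the same stable projection. Hence
$m\Theta_{\pi_0}^\st=\sum a_i\Theta_{\pi_i\circ\iota}$ on a dense subset of the
elliptic set, and so on all of it. The theorem for $\pi_0$ gives a
$\fw$-generic summand of some $\pi_i\circ\iota$ with $a_i\neq0$. As $\iota$ is
an isomorphism on $U$, this $\pi_i$ is $\fw$-generic.
\end{proof}

\emph{In Sections \ref{Green}--\ref{proof 1} the group $G$ is semisimple and
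simply connected.}

\section{Green functions}\label{Green}
\subsection{A special vertex}
We use Bruhat--Tits theory as in \cite{Ti}. Let $\breve F$ be the completed
maximal unramified extension of $F$, with Frobenius $\Fr$. Let $S_0\subset T_0$
be the maximal $\breve F$-split torus, $r$ its dimension, and $\mA$ its
apartment. The simple roots of $S_0$ in $B$ are linearly independent and
permuted by $\Fr$, and $\Fr$ has a fixed point on $\mA$. So we can choose an
$\Fr$-fixed point $x_0\in\mA$ such that every simple root is the gradient of an
affine root vanishing at $x_0$. It is a special vertex. The affine Weyl group
is $W_\aff=X\rtimes W_0$, where $X$ is a lattice and $W_0$ is the stabilizer of
$x_0$. The dominant alcove $C$ with vertex $x_0$ is $\Fr$-stable. Determinants
below are taken on $X$.

An $\Fr$-stable face $\ff$ of $C$ defines a parahoric subgroup
$K_\ff\subset G(F)$. It maps onto $\sG_\ff(\bF_q)$ with pro-$p$ kernel
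$K_\ff^+$, where $\sG_\ff$ is connected reductive with Weyl group
$W_\ff\subset W_\aff$. The root system of $\sG_{x_0}$ is reduced and contains
the simple roots, so it consists of the non-divisible roots of $S_0$.

\begin{lemma}\label{regular lift}
A unipotent element $u\in K_{x_0}$ whose image in $\sG_{x_0}$ is regular is
regular in $G$.
\end{lemma}
\begin{proof}
We work over $\breve F$. By the Iwasawa decomposition we may conjugate $u$
inside the parahoric subgroup so that $u\in U(\breve F)$. Write $u=\prod u_a$,
the product over the non-divisible positive roots, with each $u_a$ in the root
group $U_a$ and in the parahoric subgroup. Suppose that $u$ is not regular.
Then one of its absolute simple root coordinates vanishes, and so do the Galois
conjugates of that coordinate. Thus $u_a\in U_{2a}$ for some simple $a$, where
$U_{2a}=1$ if $2a$ is not a root. Since $2a$ is not a root of $\sG_{x_0}$, the
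image of $u_a$ is trivial. So the image of $u$ is not regular.
\end{proof}

\subsection{The functions $f_w$}
For $w\in W_\ff$ let $\sT_w\subset\sG_\ff$ be a maximal torus of type $w$. Let
$Q^\ff_w$ be its Green function \cite{DL}, an integer-valued class function
supported on unipotent elements. Inflate it to $K_\ff$, extend it by zero, and
put
\[
f_w^\ff=Q_w^\ff/\vol(K_\ff).
\]
If $\ff'$ is an $\Fr$-stable face of $\ff$, then $Q_w^{\ff'}$ is the
Harish-Chandra induction of $Q_w^\ff$. So $f_w^{\ff'}$ is the average of the
$K_{\ff'}$-conjugates of $f_w^\ff$, and the two functions have the same orbital
integrals.

Consider pairs $(w,\ff)$, where $w\in W_\aff$ and $\ff$ is a facet of $\mA$
stable under $w\Fr$. The group $W_\aff$ acts on them by
$y(w,\ff)=(yw\Fr(y)^{-1},y\ff)$. Every orbit contains a pair in which $\ff$ is
a face of $C$. That face is unique and $\Fr$-stable, and then $w\in W_\ff$ is
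unique up to $\Fr$-conjugacy in $W_\ff$. Thus every pair determines a function
$f_w^\ff$. Since the fixed space $\mA^{w\Fr}$ is connected, the orbital
integrals of this function depend only on the $\Fr$-conjugacy class of $w$. We
write $f_w$ for any one of these functions. For $w\in W_0$ we take
$f_w=f_w^{x_0}$.

\begin{prop}\label{freg}
The function
\[
f_\reg=\frac1{|W_0|}\sum_{w\in W_0}\det(q-w\Fr)\,f_w
\]
satisfies $\mu_\mO(f_\reg)=0$ for every non-regular $\mO$.
\end{prop}
\begin{proof}
Put $\sG=\sG_{x_0}$. We have $\det(q-w\Fr)=|\sT_w(\bF_q)|$. The average of
these numbers over $W_0$ is $q^r$, because the positive exterior powers of
$X\otimes\mathbb Q$ have no $W_0$-invariants. Let
$\phi=|W_0|^{-1}\sum|\sT_w(\bF_q)|Q_w$. The orthogonality relations
\cite[Theorem 6.9]{DL} give $(\phi,Q_w)=1$ for all $w$, so $(\phi,\phi)=q^r$.

There are $|\sG(\bF_q)|/q^r$ regular unipotent elements, and every $Q_w$ equals
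$1$ on them \cite[Theorem 9.16]{DL}. So $\phi=q^r$ on these elements, and they
account for all of $(\phi,\phi)$. Hence $\phi$ vanishes elsewhere. Now apply
Lemma \ref{regular lift}.
\end{proof}

\subsection{Stable equivalence}
Write $f\sim f'$ if $f$ and $f'$ have the same stable orbital integrals at all
topologically unipotent regular semisimple elements. Call $w\in W_\aff$
\emph{elliptic} if $\mA^{w\Fr}$ is a point.

\begin{lemma}\label{stable Green}
There is a universal $q_0$ such that the following holds for $q\geq q_0$. If
$w,w'\in W_\aff$ are elliptic and their images in $W_0$ are $\Fr$-conjugate,
then $f_w\sim f_{w'}$.
\end{lemma}
\begin{proof}
We may assume that the fixed point of $w\Fr$ lies in a face $\ff$ of $C$, and
similarly for $w'$. By Lang's theorem there is a $g$ in the parahoric subgroup
of $\ff$ over $\breve F$ such that $g^{-1}\Fr(g)$ represents $w$. Then
$S=gS_0g^{-1}$ and $T=gT_0g^{-1}$ are anisotropic $F$-tori. We have
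$T(F)\subset K_\ff$, and both $S(F)$ and $T(F)$ map onto $\sT_w(\bF_q)$ with
pro-$p$ kernel. So the prime-to-$p$ torsion subgroup $\Sigma$ of $T(F)$ lies in
$S(F)$ and is identified with $\sT_w(\bF_q)$. Define $S',T',\Sigma'$ from $w'$.
By the hypothesis on $w$ and $w'$, conjugation by an element of $G(\breve F)$
gives an $F$-isomorphism $T\to T'$.

A root of $S$ is trivial on $O(q^{r-1})$ elements of $\Sigma$. A nontrivial
$\Fr$-fixed element of the Weyl group of $S$ fixes $O(q^{r-1})$ elements of
$\Sigma$, and the same number of characters. The implied constants are
universal, and $|\Sigma|\geq(q-1)^r$. So for large $q$ there is a character
$\theta$ of $\Sigma$ fixed by no such element. Let $\theta'$ be the
corresponding character of $\Sigma'$.

Up to sign, the Deligne--Lusztig character $R^\theta$ of $\sG_\ff(\bF_q)$ is
irreducible and cuspidal, and it induces to a supercuspidal representation of
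$G(F)$ \cite[Proposition 6.6]{MP}. Hence
\[
\Phi(\gamma)=O_\gamma\big(R^\theta/\vol K_\ff\big)
\]
is, up to sign, a supercuspidal character on the elliptic set, and the
non-elliptic regular orbital integrals of $R^\theta$ vanish. Define $\Phi'$
from $\theta'$. On topologically unipotent elements $R^\theta/\vol K_\ff$
equals $f_w^\ff$. It therefore suffices to prove $(\Phi-\Phi')^\st=0$.

Let $\gamma=su$ be the topological Jordan decomposition of an elliptic element,
and call $\gamma$ \emph{very regular} if $s$ is regular in $G$. This property
depends only on the stable class. Two elements of $K_\ff$ of order prime to $p$
with the same reduction are $K_\ff^+$-conjugate. An element of $\Sigma$ which
is regular in $G$ has regular reduction. So for very regular $\gamma$ the
character formula \cite[Theorem 4.2]{DL} shows that $\Phi(\gamma)$ is the sum
of $\theta(t)$ over all pairs
\[
t\in\Sigma,\qquad h\in G(F)/T(F)K_\ff^+,\qquad h^{-1}sh\in tK_\ff^+ .
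\]
For given $t$ there is exactly one such coset if $t$ is $G(F)$-conjugate to
$s$, and none otherwise. (When there is one, $h^{-1}\gamma h\in T(F)K^+_\ff$
automatically.) Thus
\begin{equation}\label{very regular}
\Phi(\gamma)=\sum_{t\in\Sigma,\ t\text{ conjugate to }s}\theta(t).
\end{equation}
The sum of $\Phi$ over the stable class of $\gamma$ is then the sum of
$\theta(t)$ over the $t\in\Sigma$ stably conjugate to $s$. This is the same for
$\Phi'$. So $(\Phi-\Phi')^\st$ vanishes on very regular elements.

We have $|D(\gamma)|=1$ for very regular $\gamma$. By \eqref{very regular}, the
contribution of these elements to $\langle\Phi,\Phi\rangle=1$ is
\[
\frac1{|W_T||\Sigma|}\sum_{s\in\Sigma\text{ regular}}
\Big|\sum_{y\in W_T}\theta(ys)\Big|^2=1-O(q^{-1}),
\]
because the same sum over all $s\in\Sigma$ gives $1$. The same holds for
$\Phi'$. Consequently $\|(\Phi-\Phi')^\st\|^2=O(q^{-1})$, with a universal
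constant. But this number equals $\langle(\Phi-\Phi')^\st,\Phi-\Phi'\rangle$,
which lies in $N^{-1}\bZ$ by \eqref{bounded}. So it is zero for large $q$.
\end{proof}

\subsection{The Euler--Poincar\'e function}
Let
\[
f_\EP=\sum_\ff(-1)^{\dim\ff^\Fr}\,1_{K_\ff}/\vol(K_\ff),
\]
the sum over the $\Fr$-stable faces of $C$. Its regular semisimple orbital
integrals are $1$ at elliptic elements and $0$ elsewhere \cite[Theorem 2]{Ko}.
By (H3), this gives $\mu_\mO(f_\EP)=0$ for $\mO\neq0$, and
$\Gamma_0f_\EP(1)=1$ on the elliptic set. Comparing the terms of degree zero in
(H1), we get for supercuspidal $\pi$
\begin{equation}\label{formal degree}
c_0(\Theta_\pi)\,f_\EP(1)=d(\pi).
\end{equation}

\begin{prop}\label{fEP}
For $q\geq q_0$ we have
\[
f_\EP\sim\frac1{|W_0|}\sum_{w\in W_0}\det(1-w\Fr)\,f_w .
\]
\end{prop}
\begin{proof}
The average of the $Q_w^\ff$ over $w\in W_\ff$ is the characteristic function
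of the unipotent set \cite[(7.14.1)]{DL}. Therefore
\[
f_\EP\sim\sum_\ff\frac{(-1)^{\dim\ff^\Fr}}{|W_\ff|}\sum_{w\in W_\ff}f_w .
\]
This is a sum over the $W_\aff$-orbits of pairs $(w,\ff)$, each weighted by the
inverse order of its stabilizer. Let $Z_w$ be the centralizer of $w\Fr$ in
$W_\aff$. The total coefficient of the class of $w$ is the orbifold Euler
characteristic of $\mA^{w\Fr}/Z_w$. The group $Z_w$ has a subgroup of finite
index which acts on $\mA^{w\Fr}$ as a cocompact lattice of translations. So the
coefficient is $1/|Z_w|$ if $w$ is elliptic, and $0$ otherwise.

Let $v\in W_0$. The elements of $Xv$ are elliptic if and only if
$\det(1-v\Fr)\ne0$. In that case $X$ acts freely on $Xv$ by $\Fr$-conjugation,
with $\det(1-v\Fr)$ orbits. So the sum of $1/|Z_w|$ over the classes above the
class of $v$ is $\det(1-v\Fr)/|Z_{W_0}(v\Fr)|$. We conclude by Lemma
\ref{stable Green}.
\end{proof}

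\section{Integrality at primes dividing $q-1$}\label{integrality}
Choose a universal $\ell_0\geq q_0$ which exceeds $N$, $\kappa$, and the number
of components of the center of every connected reductive subgroup of maximal
rank of $G_{\overline F}$. In this section $\ell\geq\ell_0$ is a prime dividing
$q-1$.

\begin{lemma}\label{Levi}
The centralizer $G_s$ of an element $s\in G(F)$ of order $\ell$ is a Levi
subgroup of a proper $F$-parabolic subgroup.
\end{lemma}
\begin{proof}
The group $G_s$ is connected. By the choice of $\ell_0$, the element $s$ lies
in its connected center $Z$. The group $\Gamma_F$ acts on $X_*(Z)$ through a
group of order dividing $\kappa$, and it acts trivially on $\mu_\ell$. Hence
$Z(F)[\ell]=X_*(Z)^{\Gamma_F}\otimes\mu_\ell$. So $s$ lies in the maximal split
subtorus $A$ of $Z$. It follows that $A\neq1$ and $G_s=Z_G(A)$.
\end{proof}

\begin{prop}\label{integral}
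Let $\pi$ be supercuspidal.
\begin{enumerate}
\item We have $d(\pi)^{-1}\in\Zb_\ell$.
\item Let $H\subset G(F)$ be a compact open subgroup and $h:H\to\Zb_\ell$ a
locally constant class function. Then $\Theta_\pi(h)/\vol(H)\in\Zb_\ell$.
\end{enumerate}
\end{prop}
\begin{proof}
The representation $\pi$ has a $G(F)$-stable $\Zb_\ell$-lattice $V$
\cite[II.4.12]{Vi}. For an open pro-$p$ subgroup $K$, the module $V^K$ is a
free direct summand of finite rank. So there is a $\Zb_\ell$-valued matrix
coefficient $m(g)=\langle gv,v^\vee\rangle$ with $m(1)=1$. Schur orthogonality
gives $d(\pi)^{-1}=\int m(g)m(g^{-1})dg$, which proves (1).

For (2), let $K$ be an open normal pro-$p$ subgroup of $H$ such that $h$
factors through $H/K$. Let $\chi$ be the character of $H/K$ on $V^K$. We claim
that $\chi(\gamma)=0$ whenever $\gamma\in H$ has a nontrivial $\ell$-part $s$.

Let $s_1$ be a power of $s$ of order $\ell$. By Lemma \ref{Levi}, $G_{s_1}$ is
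a Levi subgroup of a proper parabolic subgroup $P$, and it contains $\gamma$.
The unipotent radical $U_P(F)$ is an increasing union of $s$-stable compact
open subgroups $U_0$. As $\pi$ is cuspidal, $V^K\subset\ker e_{U_0}$ for one of
them. The element $s_1$ has no nontrivial fixed point on the pro-$p$ group
$U_0$. By coprime action it fixes no nontrivial irreducible character of $U_0$.
So $\langle s\rangle$ permutes freely the isotypic summands of $\ker e_{U_0}$,
and this module is induced from the trivial subgroup of $\langle s\rangle$. Its
direct summand $V^K$ is therefore projective over $\Zb_\ell[\langle s\rangle]$.
So are the eigenspaces on $V^K$ of the $\ell'$-part of $\gamma$. The trace of
$s$ on each of them is zero, and the claim follows.

Let $g\in H/K$ have order prime to $\ell$, and let $E$ be a Sylow
$\ell$-subgroup of its centralizer $Z(g)$. By the claim,
\[
\frac{\chi(g)}{|E|}=\frac1{|E|}\sum_{y\in E}\chi(gy)=\on{tr}\big(g\mid(\pi^K)^E\big)
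\in\Zb_\ell .
\]
Finally, $\Theta_\pi(h)/\vol(H)$ is the sum of $\chi(g)h(g)/|Z(g)|$ over the
conjugacy classes of $H/K$.
\end{proof}

For a linear combination $\Theta$ of irreducible characters, a function
$f\in C_c^\infty(G(F))$ and a square $t\in F^\times$, put
\[
J_t(\Theta,f)=\sum_\mO c_\mO(\Theta)\,|t|^{-\frac12\dim\mO}\,\mu_\mO(f).
\]

\begin{prop}\label{J}
The following hold when $t$ is small enough, depending on the other data.
\begin{enumerate}
\item If $\pi$ is supercuspidal and $w\in W_0$, then
$J_t(\Theta_\pi,f_w)\in\Zb_\ell$.
\item If $\Theta$ is a stable distribution and $f\sim f'$, then
$J_t(\Theta,f)=J_t(\Theta,f')$.
\end{enumerate}
\end{prop}
\begin{proof}
Fix a faithful representation of $G$. Let $\omega\subset\fg(F)$ be the set of
elements whose eigenvalues all have absolute value at most $|p|^2$. The map
$\exp$ is a homeomorphism of $\omega$ onto an open and closed set of
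topologically unipotent elements. Both sets are preserved by stable conjugacy.
Put $f^\flat=1_\omega\cdot(f\circ\exp)$.

Use the self-dual measure on $\fg(F)$. Let $\phi_t$ be the function whose
Fourier transform is $Y\mapsto f^\flat(tY)$. Its support is $t$ times a fixed
compact set. For small $t$ we may therefore define $f_t=\phi_t\circ\log$,
supported near $1$. By (H2) and the homogeneity of $\mu_\mO$,
\[
\Theta(f_t)=u\,J_t(\Theta,f),
\]
where $u\in p^{\frac12\bZ}$ compares the measures on $G(F)$ and $\fg(F)$.

For $f=f_w$, the function $\vol(K_{x_0})f$ is $\Zb_\ell$-valued and invariant
under conjugation by $K_{x_0}$. Cutting off, scaling and the Fourier transform
preserve both properties. For small $t$ the function $f_t$ is supported in
$K_{x_0}$. So (1) follows from Proposition \ref{integral}(2).

If $f\sim0$, all regular semisimple stable orbital integrals of $f^\flat$
vanish. This property is preserved by scaling, and by the Fourier transform
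\cite[Corollaire 1.6]{W1}. So it holds for $f_t$, and $\Theta(f_t)=0$. This
proves (2).
\end{proof}

\section{Unramified base change}\label{base change}
\subsection{The setting}
We drop all assumptions on $q$. Fix a finite set $\Pi$ of supercuspidal
representations of $G(F)$. Fix a Moy--Prasad subgroup $K_1=G(F)_{x_0,j}$, with
$j>0$, such that $\pi^{K_1}\ne0$ for all $\pi\in\Pi$. Throughout this section
$n$ is a prime which is sufficiently large in terms of $F$, $G$, $\Pi$ and
$K_1$. Let $F'/F$ be the unramified extension of degree $n$, let $\sigma$
generate its Galois group, and let $k=\overline{\bF}_n$. We give $K_1$ and
$K_1'=G(F')_{x_0,j}$ volume one. Congruences are modulo $n$.

Since $n\nmid\kappa$, the groups $\Gamma_F$ and $\Gamma_{F'}$ have the same
image in $\on{Aut}X_*(T)$, for every maximal $F$-torus $T$. In particular the
standard parabolic subgroups over $F$ and over $F'$ are the same. The character
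$\psi'=\psi\circ(n^{-1}\on{tr}_{F'/F})$, defined through the abelianization of
$U$, is a $\sigma$-invariant generic character of $U(F')$ extending $\psi$. Put
$\fw'=(B,\psi')$.

We have $q^n\equiv q$. The formula for the order of a finite reductive group
then shows that $n$ is \emph{banal} for both $G(F)$ and $G(F')$: it divides the
pro-order of no compact subgroup. We recall what this implies for either group
(\cite[II.3]{Vi}, \cite{DHKM1,DHKM2}).
\begin{itemize}
\item[(B1)] For supercuspidal $\pi$, the formal degree $d(\pi)$ is a unit of
$\Zb_n$, and the central idempotent $e_\pi$ is defined over $\Zb_n$. The
reduction $\bar\pi$ is irreducible and projective, and spans a block of the
category of smooth $k$-representations. The map $\pi\mapsto\bar\pi$ is a
bijection onto the set of irreducible cuspidal $k$-representations.
\item[(B2)] This category has a Bernstein decomposition. The block of a
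cuspidal pair $(M,\rho)$ has the finitely generated projective generator
$i_P(\rho\otimes k[M/M^\circ])$, where $M^\circ$ is generated by the compact
subgroups of $M$.
\end{itemize}
The category has finite homological dimension, because the chain complex of the
building is a finite projective resolution of $k$.

\subsection{Tate cohomology}
Let $V$ be a smooth $k$-representation of $G(F')\rtimes\langle\sigma\rangle$.
The Tate cohomology groups $\hH^0(V)$ and $\hH^1(V)$ of $\langle\sigma\rangle$
are smooth representations of $G(F)$. We use the following facts from
\cite[\S\S3, 4, 6]{TV}.
\begin{itemize}
\item[(T1)] Let $\mathcal F$ be a $\sigma$-equivariant sheaf on a locally
profinite space $Y$. Then
$\hH^i(\Gamma_c(Y,\mathcal F))=\Gamma_c(Y^\sigma,\hH^i(\mathcal F))$.
\item[(T2)] Restriction of functions is a ring homomorphism
$\Br:C_c^\infty(G(F'),k)^\sigma\to C_c^\infty(G(F),k)$, and $f$ acts on
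$\hH^0(V)$ as $\Br(f)$.
\item[(T3)] Let $K'$ be a $\sigma$-stable open pro-$p$ subgroup and
$K=K'\cap G(F)$. Then $\Br$ identifies $\hH^0$ of the Hecke algebra of
$(G(F'),K')$ with the Hecke algebra of $(G(F),K)$.
\end{itemize}

\begin{lemma}\label{noncuspidal}
If $V$ lies in a $\sigma$-stable non-cuspidal block of $G(F')$, then
$\hH^0(V)$ and $\hH^1(V)$ have no cuspidal subquotient.
\end{lemma}
\begin{proof}
Let the block be that of $(M,\rho)$, where $M$ is the group of $F'$-points of
the standard Levi subgroup of a proper standard parabolic $P$. Put
$W(M)=N_{G(F')}(M)/M$. The inertial class of $\rho$ has fewer than $n$
conjugates under $W(M)$, and $\sigma$ permutes them. So
$\rho^\sigma\simeq\rho\chi$ for an unramified character $\chi$. As $\sigma$
acts trivially on $M/M^\circ$, we get $\rho\simeq\rho\chi^n$. Hence $\chi$ has
finite order, which is prime to $n=\on{char}k$. So $\chi$ is a power of
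$\chi^n$, and $\rho^\sigma\simeq\rho$. Extend $\rho$ to
$M\rtimes\langle\sigma\rangle$. Put $R=k[M/M^\circ]$,
$\tilde\rho=\rho\otimes R$ and $\mP=i_P\tilde\rho$. Then $\sigma$ acts
$R$-linearly on $\mP$.

We claim that $\sigma$ acts trivially on $E=\End_{G(F')}(\mP)$. Let $\bK$ be an
algebraic closure of the fraction field of $R$, and let
$\rho_\bK=\tilde\rho\otimes_R\bK$. Then $E$ embeds in
\[
E_\bK=\Hom_{G(F')}(\mP,i_P\rho_\bK)=\Hom_M(r_P\mP,\rho_\bK).
\]
The ring $R$ acts on $E_\bK$ through $\mP$, and the action of $\sigma$ commutes
with those of $R$ and $\bK$. By the geometric lemma, $E_\bK$ has an $R$-stable
filtration whose graded pieces embed in the finite-dimensional spaces
$\Hom_M(\tilde\rho,w\rho_\bK)$, for $w\in W(M)$. The image of the center of $M$
in $M/M^\circ$ acts on these spaces by pairwise distinct characters. This image
has universally bounded index, which is thus prime to $n$. So $E_\bK$ is a
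semisimple $R$-module. The $\chi$-eigenspace of $\Hom_M(\tilde\rho,w\rho_\bK)$
is $\Hom_M(\rho\chi,w\rho_\bK)$, of dimension at most one. Hence $E_\bK$ is a
sum of lines with distinct eigencharacters. On each line $\sigma$ acts by an
$n$-th root of unity, which is $1$ in characteristic $n$. The claim follows.

We have $V=L\otimes_E\mP$ with $L=\Hom_{G(F')}(\mP,V)$. Here $\sigma$ acts
diagonally, and by the claim it acts $E$-linearly on $L$. The finite filtration
$(\sigma-1)^iL$ has graded pieces on which $\sigma$ is trivial, and each of
them has a finite resolution by projective $E$-modules. The functor
$-\otimes_E\mP$ is exact. So $V$ is built, by finitely many short exact
sequences, from equivariant direct summands of sums of copies of $\mP$. By
(T1), $\hH^i(\mP)$ is parabolically induced from $P(F)$, and by (B1) it has no
cuspidal subquotient. The long exact sequence of Tate cohomology finishes the
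proof.
\end{proof}

\begin{prop}\label{lift}
For each $\pi\in\Pi$ there are a $\sigma$-invariant supercuspidal
representation $\pi'$ of $G(F')$ and a sign $\epsilon_\pi$ with the following
properties.
\begin{enumerate}
\item The map $\pi\mapsto\pi'$ is injective.
\item $\Theta_{\pi'}(\gamma)\equiv\epsilon_\pi\Theta_\pi(\gamma)$ for elliptic
$\gamma\in G(F)$.
\item If $\pi'$ is $\fw'$-generic, then $\pi$ is $\fw$-generic.
\end{enumerate}
\end{prop}
\begin{proof}
By (T1), $\hH^0(C_c^\infty(G(F'),k))=C_c^\infty(G(F),k)$, and this contains
$\bar\pi$. Decompose $C_c^\infty(G(F'),k)$ into blocks. The blocks moved by
$\sigma$ contribute nothing to $\hH^0$. By Lemma \ref{noncuspidal}, $\bar\pi$
occurs in the contribution of the block of some $\sigma$-invariant
supercuspidal representation $\pi'$.

Let $K'$ and $K$ be as in (T3), with $K'\subset K_1'$. By (T2), the central
idempotent $\Br(e_{\pi'}e_{K'})$ of the Hecke algebra of $(G(F),K)$ acts as the
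identity on $\bar\pi^K$. By (T3), the direct factor it generates is $\hH^0(A)$,
where $A=\End_k((\bar\pi')^{K'})$. Now $A$ is a direct summand of the Hecke
algebra of $(G(F'),K')$, so it is a permutation module for
$\langle\sigma\rangle$. By a theorem of Dade \cite[\S28]{Th}, for a matrix
algebra with this property $\hH^0(A)$ is zero or a matrix algebra. Therefore
\begin{equation}\label{idempotents}
\Br(e_{\pi'}e_{K'})=e_\pi e_K,\qquad \hH^0(A)=\End_k(\bar\pi^K).
\end{equation}
This proves (1).

Recall that $(e_\pi e_K)(g)=d(\pi)\on{tr}(\pi(g^{-1})\pi(e_K))$. Take $K'=K_1'$,
and put $m=\dim\pi^{K_1}$ and $m'=\dim(\pi')^{K_1'}$. Evaluating
\eqref{idempotents} at $1$ gives $d(\pi')m'\equiv d(\pi)m$. Since $A$ is a
permutation module, $\dim A\equiv\dim\hH^0(A)$, that is, $m'^2\equiv m^2$. As
$n>m$, it follows that $d(\pi')\equiv\epsilon_\pi d(\pi)$ for a sign
$\epsilon_\pi$. Evaluating \eqref{idempotents} at $\gamma^{-1}$, with $K'$
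small, gives $d(\pi')\Theta_{\pi'}(\gamma)\equiv d(\pi)\Theta_\pi(\gamma)$.
This proves (2).

A supercuspidal representation is generic if and only if it is a summand of the
Gelfand--Graev representation, and then it occurs once. Suppose that $\pi'$ is
$\fw'$-generic. Then $e_{\pi'}\ind_{U(F')}^{G(F')}\bar\psi'\simeq\bar\pi'$ is a
$\sigma$-stable direct summand. By (T1), $\hH^0(\bar\pi')$ is a direct summand
of $\ind_{U(F)}^{G(F)}\bar\psi$. The space $(\bar\pi')^{K'}$ is not free over
$k[\langle\sigma\rangle]$, because $\hH^0(A)\neq0$. So its $\hH^0$ is nonzero,
and $e_\pi e_K$ acts on it as the identity by \eqref{idempotents}. Thus $e_\pi$
does not annihilate $\ind_{U(F)}^{G(F)}\bar\psi$. Hence it does not annihilate
$\ind_{U(F)}^{G(F)}\psi$, which proves (3).
\end{proof}

\subsection{Comparison of stable projections}

\begin{prop}\label{comparison}
For $\pi_1,\pi_2\in\Pi$ and $\epsilon=\epsilon_{\pi_1}\epsilon_{\pi_2}$ we have
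\[
\langle\Theta_{\pi_1'}^\st,\Theta_{\pi_2'}\rangle
=\epsilon\,\langle\Theta_{\pi_1}^\st,\Theta_{\pi_2}\rangle .
\]
\end{prop}
\begin{proof}
Both sides satisfy \eqref{bounded} with the same $N$, and $n>2N$. So it
suffices to prove a congruence. Let
$\Psi(t)=|D(t)|\Theta_{\pi_1}^\st(t)\Theta_{\pi_2}(t^{-1})$ be the integrand in
\eqref{pairing}, and let $\Psi'$ be its analogue over $F'$. Both are bounded,
and $\Psi'$ is $\sigma$-invariant. Both take values in $\Zb_n$, since character
values at compact regular elements are algebraic integers.

\emph{Step 1: the tori.} Let $T$ be an elliptic maximal $F$-torus. It stays
elliptic over $F'$, and restriction gives $H^1(F,T)\simeq H^1(F',T)$. Moreover
$|D(t)|_{F'}=|D(t)|_F^n\equiv|D(t)|_F$. So Proposition \ref{lift}(2) gives
\begin{equation}\label{pointwise}
\Psi'(t)\equiv\epsilon\Psi(t)\qquad\text{for regular }t\in T(F).
\end{equation}
The groups $T(F')$ and $N_G(T)(F')$ have pro-order prime to $n$, so
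$H^1(\langle\sigma\rangle,-)$ is trivial on them. Also $\sigma$ acts trivially
on their quotient, which has order less than $n$. It follows that $W_T$ is the
same over $F$ and $F'$, and that elliptic $F$-tori conjugate under $G(F')$ are
conjugate under $G(F)$.

Conversely, suppose that the class of an elliptic $F'$-torus is
$\sigma$-stable. The normalizer of the torus in
$G(F')\rtimes\langle\sigma\rangle$ is compact, and it contains an element of
order $n$ above $\sigma$. This element is conjugate to $\sigma$, because
$H^1(F,G)=1$. So the class contains an $F$-torus. The other classes fall into
$\sigma$-orbits of size $n$. It therefore suffices to prove the following for
each elliptic maximal $F'$-torus $T$.
\begin{itemize}
\item[$(*)$] For every compact open $\Omega\subset T(F')$ we have
$\int_\Omega\Psi'\in\Zb_n$. If $T$ is defined over $F$ and $\Omega$ is
$\sigma$-stable, then $\int_\Omega\Psi'\equiv\epsilon\int_{\Omega^\sigma}\Psi$.
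\end{itemize}
We argue by induction on $\delta=\max_{s\in\Omega}\dim G_s$.

\emph{Step 2: regular points.} Suppose that $\Omega$ consists of regular
elements. Then $\int_\Omega\Psi'$ is a finite sum over cosets of a small open
subgroup, whose index is prime to $n$. In the $\sigma$-stable case we take this
subgroup $\sigma$-stable. Its volume in $T(F')$ is congruent to the volume of
its fixed points in $T(F)$. The cosets moved by $\sigma$ contribute a multiple
of $n$, and the other cosets meet $T(F)$. So $(*)$ follows from
\eqref{pointwise}.

\emph{Step 3: singular points.} Let $s\in\Omega$ be singular, with
$\dim G_s=\delta$. Let $L\subset\on{Lie}T(F')$ be the lattice on which the
differentials of all characters of $T$ are integral. Let $L_1$ and $L_2$ be its
intersections with the center and the derived algebra of $\fg_s$. For large
$m$ put
\[
\Omega_j(s)=s\exp(p^mL_1+p^{m+2j}L_2),\qquad I_j=\int_{\Omega_j(s)}\Psi'
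\qquad(j\geq0).
\]
The set of such $s$ is compact, and the root system of $G_s$ is locally
constant on it. So, for one large $m$, the sets $\Omega_0(s)$ lie in $\Omega$
and are equal or disjoint. The points of $\Omega_0(s)$ with centralizer of
dimension $\delta$ are those of $s\exp(p^mL_1)$.

Apply (H2) at $s$, at $s^{-1}$, and at the images of $s$ under the finitely
many classes of stably conjugate embeddings of $T$. After enlarging $m$, it
shows that $\Psi'(s\exp(Y_1+Y_2))$, for $Y_i\in p^mL_i$, is independent of
$Y_1$. It is a sum of homogeneous functions of $Y_2$, of integer degrees
between $0$ and $\dim G-\dim T$. Since $L_2\neq0$, we get
$I_j=\sum_{i=1}^{\dim G}b_iy^{ij}$ for some constants $b_i$, where
$y=|p^2|_{F'}$. Write $P(x)=\prod_{i=1}^{\dim G}(x-y^i)=\sum_jP_jx^j$. Then
$\sum_jP_jI_j=0$, that is,
\begin{equation}\label{recursion}
P(1)\,I_0=\sum_jP_j\int_{\Omega_0(s)\smallsetminus\Omega_j(s)}\Psi' .
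\end{equation}
We have $y\equiv|p^2|_F$, so $P(1)$ is a unit of $\Zb_n$ for large $n$. The
induction hypothesis applies to the sets
$\Omega_0(s)\smallsetminus\Omega_j(s)$ and to
$\Omega\smallsetminus\bigcup_s\Omega_0(s)$. This proves the integrality in
$(*)$.

In the $\sigma$-stable case, $\sigma$ permutes the sets $\Omega_0(s)$, and
those it moves contribute a multiple of $n$. If $\Omega_0(s)$ is
$\sigma$-stable, so is the coset $s\exp(p^mL_1)$ of a pro-$p$ group, and we may
take $s\in T(F)$. For large $m$, the identity \eqref{recursion} also holds over
$F$ for the sets $\Omega_j(s)^\sigma$, with $|p^2|_F$ in place of $y$. The
coefficients of the two identities are congruent. The congruence in $(*)$ now
follows from the induction hypothesis.
\end{proof}

\section{Proof of Theorem \ref{main 1}}\label{proof 1}
\subsection{The $\SL_2$-example}
For $\SL_2$ we have $W_0=\{1,s\}$. Both Green functions equal $1$ on the
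regular unipotent elements, while $Q_1(1)=1+q$ and $Q_s(1)=1-q$. The function
$f_\reg=\frac12((q-1)f_1+(q+1)f_s)$ vanishes at the identity, and
$f_\EP\sim f_s$. Hence
\[
f_\reg-f_\EP\sim(q-1)\,\frac{f_1+f_s}2 .
\]
Under $J_t$, the function $f_\reg$ detects Whittaker models and $f_\EP$ gives
the formal degree. This explains the observation in Section \ref{opening}.

\subsection{The case where $q-1$ has a large prime divisor}

\begin{prop}\label{good q}
Theorem \ref{main 1} holds if $q-1$ has a prime divisor $\ell\geq\ell_0$.
\end{prop}
\begin{proof}
Put $\Theta=\sum a_i\Theta_{\pi_i}$, discarding the terms with $a_i=0$. By (H1)
and \eqref{bounded}, we have $a_i\in N^{-1}\bZ\subset\Zb_\ell$. A linear
combination of elliptic tempered characters which is stable on the elliptic set
is a stable distribution \cite[Theorem 6.1]{A1}. So $\Theta$ is stable.

Suppose that no $\pi_i$ is $\fw$-generic. Since $\Theta$ is stable, the group
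$G_{\rm ad}(F)$ permutes the $\pi_i$. This group acts transitively on Whittaker
data, so no $\pi_i$ is generic for any datum. An irreducible representation
with $c_\mO\neq0$ for a regular $\mO$ is generic for some datum (\cite{MW}, and
\cite{V1} for $p=2$). Hence $c_\mO(\Theta)=0$ for all regular $\mO$, and
Proposition \ref{freg} gives
\[
J_t(\Theta,f_\reg)=0 .
\]
The number $c_0(\Theta)$ is the component of degree zero of
$\Theta_\pi^\st\circ\exp$ on small elliptic elements, so it equals
$c_0(\Theta_\pi)$. By \eqref{formal degree},
\[
J_t(\Theta,f_\EP)=d(\pi).
\]
We have $q>\ell\geq q_0$. Propositions \ref{fEP} and \ref{J} now give, for
small $t$,
\[
d(\pi)=\frac1{|W_0|}\sum_{w\in W_0}\big(\det(1-w\Fr)-\det(q-w\Fr)\big)\,
J_t(\Theta,f_w)\ \in\ (q-1)\Zb_\ell .
\]
This contradicts Proposition \ref{integral}(1).
\end{proof}

\subsection{The general case}
By Lemma \ref{reduction} we may keep the assumption that $G$ is semisimple and
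simply connected. Adding a term with coefficient zero if necessary, we may
assume that $\pi=\pi_1$. We have
$a_i=\langle\Theta_\pi^\st,\Theta_{\pi_i}\rangle$. Since the stable projection
is an orthogonal projection,
\[
a_1=\|\Theta_\pi^\st\|^2=\sum_ia_i^2 .
\]
Apply Section \ref{base change} to $\Pi=\{\pi_i\}$, with $n>\max(\ell_0,q)$. Put
$a_i'=\epsilon_{\pi_1}\epsilon_{\pi_i}a_i$. Proposition \ref{comparison} gives
$\langle\Theta_{\pi'}^\st,\Theta_{\pi_i'}\rangle=a_i'$. In particular
\[
\|\Theta_{\pi'}^\st\|^2=a_1'=a_1=\sum_i(a_i')^2 .
\]
The $\Theta_{\pi_i'}$ are orthonormal, so this is the case of equality in
Bessel's inequality. Therefore
\[
\Theta_{\pi'}^\st=\sum_ia_i'\Theta_{\pi_i'}
\]
on the elliptic set of $G(F')$.

Let $\ell$ be a prime divisor of $(q^n-1)/(q-1)$. If $\ell$ divided $q-1$, it
would divide $n$, which is impossible because $n>q$. So $q$ has order $n$
modulo $\ell$, and $\ell>n>\ell_0$. The residue field of $F'$ has $q^n$
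elements, and $\ell_0$ is universal. Thus Proposition \ref{good q} applies over
$F'$, and some $\pi_i'$ with $a_i'\neq0$ is $\fw'$-generic. By Proposition
\ref{lift}(3), the representation $\pi_i$ is $\fw$-generic. This proves Theorem
\ref{main 1}.\qed

\section{Proof of Theorems \ref{main 2} and \ref{main 3}}\label{proof 2}
Now $G$ is again any quasi-split reductive group. We use the heredity theorem
for Whittaker models \cite{Ro,CS}. It attaches to a standard parabolic subgroup
$P$ with Levi subgroup $M$ a Whittaker datum $\fw_M$ of $M$, such that
$i_P\rho$ has a $\fw$-generic irreducible subquotient whenever $\rho$ is
$\fw_M$-generic.

\subsection{Proof of Theorem \ref{main 2}}
We argue by induction on $\dim G$. Let $\Pi$ be a Fargues--Scholze packet.
Suppose that some member of $\Pi$ is a subquotient of $i_P\rho$, with $P\neq G$
and $\rho$ irreducible. By induction there is a $\fw_M$-generic $\rho_1$ with
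$\varphi_{\rho_1}=\varphi_\rho$. Parameters are compatible with parabolic
induction \cite[Corollary IX.7.3]{FS}, so the $\fw$-generic subquotient of
$i_P\rho_1$ lies in $\Pi$.

Otherwise all members of $\Pi$ are supercuspidal. Let $\pi\in\Pi$. By
Proposition \ref{denominator}, $\Theta_\pi^\st$ is a finite linear combination
of characters of members of $\Pi$. By Theorem \ref{main 1}, one of them is
$\fw$-generic.\qed

\subsection{Proof of Corollary \ref{Whit}}
(1) Let $\pi$ be irreducible. By Theorem \ref{main 2}, the packet of $\pi^\vee$
has a $(B,\psi^{-1})$-generic member $\tau$. Then $\tau^\vee$ is a quotient of
$\ind_{U(F)}^{G(F)}\psi$. It lies in the packet of $\pi$, since parameters are
compatible with contragredients \cite[Theorem IX.0.5]{FS}. So
$z(\pi)=z(\tau^\vee)=0$. As $\pi$ is arbitrary, $z=0$.

(2) The packet of $\pi$ consists of supercuspidal representations. By Theorem
\ref{main 1} and the proof of Proposition \ref{denominator}, a $\fw$-generic
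representation occurs in the cohomology of some $i_1^*T_Vi_{1*}\pi$. The
functor of $(U(F),\psi)$-coinvariants is exact, and the assertion follows.\qed

\subsection{Proof of Theorem \ref{main 3}}
The next lemma is known; see \cite{HO,Di}. We recall the argument.

\begin{lemma}\label{generic discrete}
Let $\rho$ be a supercuspidal representation of $M(F)$. If $i_P\rho$ has a
discrete series subquotient, then every generic irreducible subquotient of
$i_P\rho$ is in the discrete series.
\end{lemma}
\begin{proof}
For a Levi subgroup $L\supset M$ with split center $A_L$, let $o_L$ be the
order of the pole at $\rho$ of Harish-Chandra's function $\mu^L$, along a
generic line. By \cite[Corollaire 8.7]{He}, if the representation of $L(F)$
induced from $\rho$ has an essentially square-integrable subquotient, then
$o_L=\dim A_M/A_L$. A generic subquotient of $i_P\rho$ is an irreducible
standard module $i_Q(\tau\otimes\chi)$ \cite{HeM,HO}. Here $\tau$ is a tempered
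representation of the Levi subgroup $L_1$ of $Q$. It is a summand of the
representation induced from a discrete series representation of some
$L\subset L_1$. After conjugating $(M,\rho)$, we may assume that it is the
cuspidal support of the twist of this last representation by $\chi$.

Suppose that $L\neq G$. Then $o_G>o_L$. The $\mu$-function of a discrete series
representation is regular on the unitary axis, so the product formula \cite{W2}
gives $o_{L_1}\leq o_L<o_G$. Hence the $\mu$-function of $\tau$ has a pole at
$\chi$ along a generic line, and the product of intertwining operators
$J_{Q|\bar Q}J_{\bar Q|Q}$ vanishes there. The operator $J_{\bar Q|Q}$ is
regular and invertible at $\chi$, since the standard module is irreducible. So
$J_{Q|\bar Q}$ vanishes at $\chi$ along this line. This is impossible, as one
sees by applying it to functions supported in the open cell. Thus $L=G$. Since
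the central character is unitary, the lemma follows.
\end{proof}

Assume (S), and let $\Pi$ be a packet of discrete series of $G(F)$. By (S) and
\cite[Theorem 6.1]{A1}, there is a stable distribution
$\Theta=\sum_{\tau\in\Pi}c_\tau\Theta_\tau$ with all $c_\tau>0$. Let $P$ be
minimal among the standard parabolic subgroups with $r_P\Theta\neq0$; we allow
$P=G$. By positivity and minimality, $r_P\Theta$ is a positive combination of
supercuspidal characters of the Levi subgroup $M(F)$.

By Casselman's formula \cite{Cas}, the function $\delta_P^{1/2}r_P\Theta$
agrees with $\Theta$ at $ma$, for $m$ elliptic in $M(F)$ and $a\in A_M(F)$
sufficiently contracting. Since $r_P\Theta$ is $A_M(F)$-finite, it is therefore
stable on the elliptic set of $M(F)$. Take a nonzero component of $r_P\Theta$
with a fixed central character, and twist it by an unramified character
$\chi^{-1}$ so that the central character becomes unitary. We obtain a stable
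function $\sum b_\rho\Theta_\rho$, with all $\rho$ supercuspidal and all
$b_\rho>0$. It equals its own stable projection:
\[
\sum b_\rho\Theta_\rho=\sum b_\rho\Theta_\rho^\st .
\]
Discrete series characters are linearly independent on the elliptic set, and by
(S) there is no cancellation on the right. So each $\Theta_\rho^\st$ involves
only representations that occur on the left. By Theorem \ref{main 1}, one of
these representations, say $\rho_1$, is $\fw_M$-generic. Now $\rho_1\chi$ occurs
in $r_P\tau$ for some $\tau\in\Pi$. By Lemma \ref{generic discrete}, the
$\fw$-generic subquotient of $i_P(\rho_1\chi)$ is in the discrete series, and it
has the same cuspidal support as $\tau$. This proves the first assertion.

Under the additional hypothesis, this generic representation lies in $\Pi$. The
same argument applies to every Levi subgroup, and heredity gives the assertion
for tempered packets.\qed

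\end{document}
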